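\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title{The Anderson transition\\ in power-law random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Power-law random band matrices are Gaussian Hermitian matrices whose entries decay like $|x-y|^{-\alpha}$. In 1996 Mirlin, Fyodorov, Dittes, Quezada and Seligman predicted that their eigenvectors undergo a localization transition at $\alpha=1$. We prove that the transition occurs at this point for every fixed bandwidth, in both the real and the complex symmetry class. For $\alpha>1$ the eigenvectors are localized throughout the spectrum, their mass beyond distance $L$ is typically $L^{2-2\alpha+o(1)}$, and the local eigenvalue statistics are Poisson at every energy. For $1/2<\alpha\le1$ the mean inverse participation ratio tends to zero, however weak the hopping. The proofs use spectral averaging, written as a Kac--Rice formula for a matrix pencil with a position-dependent weight. The intensity of the roots of this pencil stays bounded precisely when $\alpha>1$.
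\end{abstract}

\section{Introduction}

Let $\Lambda\subset\Z$ be finite and put $\jb r=1+|r|$. For $\psi\in\mathbb C^\Lambda$ and $Y\subset\Lambda$ we write $\|\psi\|_Y^2=\sum_{y\in Y}|\psi(y)|^2$. For a matrix $A$, the symbols $\|A\|$ and $\|A\|_p$ denote the operator and Schatten norms, and $|A|=(A^*A)^{1/2}$.

Let $H=(H_{xy})_{x,y\in\Lambda}$ be real symmetric or complex Hermitian, with independent centred Gaussian entries on and above the diagonal. In the complex case the off-diagonal entries are circular. We write $V_x=H_{xx}$ and $\sigma_{xy}^2=\E|H_{xy}|^2$, and call an off-diagonal entry $H_{xy}$ a \emph{link} of length $|x-y|$. Fix $\alpha>1/2$ and $C_0\ge1$. We say that $H$ belongs to the class $\cH=\cH(\alpha,C_0)$ if
\begin{equation}\label{class}
\sigma_{xx}\ge C_0^{-1},\qquad \sigma_{xy}\le C_0\jb{x-y}^{-\alpha}\qquad(x,y\in\Lambda).
\end{equation}
This class is preserved when sites are deleted or links are set to zero. The \emph{power-law random band matrix} (PRBM) is the case
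\begin{equation}\label{prbm}
\Lambda=\{1,\dots,N\},\qquad \sigma_{xy}=a(|x-y|),\qquad C_0^{-1}\jb r^{-\alpha}\le a(r)\le C_0\jb r^{-\alpha}.
\end{equation}
The customary choice $a(r)^2=(1+(r/b)^{2\alpha})^{-1}$ is covered for every bandwidth $b>0$. Constants $C,c>0$ may depend on $\alpha$, $C_0$ and fixed auxiliary exponents, but never on $\Lambda$.

Let $(\lambda_j,\psi_j)$ be the eigenvalues and unit eigenvectors of $H$. The eigenpair seen from the site $x$ has the probability law
\begin{equation}\label{Qx}
Q_x(\mathcal A)=\E\sum_j|\psi_j(x)|^2\,\one\{(\lambda_j,\psi_j)\in\mathcal A\}.
\end{equation}
The average of $Q_x$ over $x$ is the law of a uniformly chosen eigenpair. The usual order parameter for localization is the mean inverse participation ratio
\begin{equation}\label{ipr}
I_N=\frac1N\,\E\sum_j\sum_x|\psi_j(x)|^4=\frac1N\sum_x\int|\psi(x)|^2\,dQ_x .
\end{equation}
It stays positive as $N\to\infty$ for localized eigenvectors and tends to zero for extended ones.

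\subsection{An overview of previous works}

The PRBM was introduced in \cite{MFDQS} and has become a standard model of the Anderson transition \cite{EM}. The predicted picture does not depend on $b$. Eigenvectors should be extended for $\alpha<1$, critical at $\alpha=1$, and localized with power-law tails for $\alpha>1$. The threshold reflects the resonance counting of Anderson \cite{And} and Levitov \cite{Lev}: a site has about $\sum_y\sigma_{xy}$ resonant partners.

For $\alpha>1$, localization at sufficiently \emph{weak} hopping follows from the fractional moment method of Aizenman and Molchanov \cite{AM}. That argument does not reach large $b$, and transfer matrices are unavailable because the range is infinite. Jak\v si\'c and Molchanov \cite{JM} treated one-dimensional operators with deterministic hopping that decays as a large power. For matrices with a sharp band, the transition as the bandwidth grows with $N$ was established in \cite{YY,ER,Dr}. For power-law profiles with large, growing bandwidth, Fan, Yang and Yin \cite{FYY} proved lower bounds on the localization length.

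The closest earlier results concern the ultrametric ensemble, a hierarchical version of the PRBM. Von Soosten and Warzel proved localization and Poisson statistics in the range corresponding to $\alpha>1$ \cite{vSW1}, and delocalization in part of the complementary range \cite{vSW2}. In the ultrametric ensemble, large neighbouring blocks interact only through weak entries. In the PRBM they interact through links of all lengths, and the short ones are strong. To our knowledge, the location of the transition for the PRBM with an arbitrary fixed bandwidth has remained open.

\subsection{Overview of the paper}

Fyodorov \cite{F} counts the zeros of the determinant of a matrix pencil \emph{together with their null vectors}, by means of the Kac--Rice formula. We write spectral averaging in a similar form for the real pencil
\[
B(z)=H-E-z\Gamma,\qquad \Gamma=\diag(\eta_y),\quad \eta_y\ge0,\quad E\in\R,
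\]
and adapt the weight $\eta$ to the decay of the links.

Let $B^{(y)}(z)$ be $B(z)$ with row and column $y$ removed. Let $h_y$ be the $y$-th column of $H$ without its diagonal entry. Define
\begin{equation}\label{phiv}
\varphi^y(z)=\begin{pmatrix}1\\-B^{(y)}(z)^{-1}h_y\end{pmatrix},\qquad
v_y(z)=E+z\eta_y+h_y^*B^{(y)}(z)^{-1}h_y,
\end{equation}
where the entry $1$ is at the site $y$. Neither quantity depends on $V_y$. Let $H^{y,z}$ be $H$ with $V_y$ replaced by $v_y(z)$. Its pencil has the root $z$, with null vector $\varphi^y(z)$.

\begin{theorem}[Kac--Rice formula for a weighted pencil]\label{KR}
Let $H$ be a random Hermitian matrix whose diagonal entries are independent of each other and of the off-diagonal part, with densities $\rho_y$. Almost surely the roots $z_j$ of $\det B(z)$ are real and simple. Normalize the null vectors by $\psi_j^*\Gamma\psi_j=1$. Then, for every Borel function $F\ge0$ and every $y$ with $\eta_y>0$,
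\begin{equation}\label{KR1}
\E\sum_j|\psi_j(y)|^2F(z_j,H)=\int_\R\E\big[\rho_y(v_y(z))\,F(z,H^{y,z})\big]\,dz .
\end{equation}
Consequently
\begin{equation}\label{KR2}
\E\sum_jF(z_j,H)=\sum_{y:\,\eta_y>0}\eta_y\int_\R\E\big[\rho_y(v_y(z))\,F(z,H^{y,z})\big]\,dz .
\end{equation}
\end{theorem}

The proof is in Appendix A. We write $\varphi^x(E)$ and $v_x(E)$ for the values of \eqref{phiv} at $z=0$, and $G=(H-E)^{-1}$. For events $\mathcal A$ that are unchanged when the vector is rescaled, the case $\Gamma=1$ of \eqref{KR1} reads
\begin{equation}\label{Qformula}
Q_x(\mathcal A)=\int_\R\E\big[\rho_x(v_x(E))\,\one\{(E,\varphi^x(E))\in\mathcal A\}\big]\,dE .
\end{equation}
The Schur complement formula gives
\begin{equation}\label{Gphi}
G\delta_x=\frac{\varphi^x(E)}{V_x-v_x(E)} .
\end{equation}

Section 2 states and discusses the results. Section 3 derives upper and lower bounds on the number of roots of the pencil, and uses them to prove delocalization. Section 4 proves localization and Poisson statistics.

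\section{Discussion of the main results}

\subsection{Counting the roots of a weighted pencil: an informal introduction}

For a real matrix, the representation of \cite{F} assigns to the pairs $(z,\psi)$ the density $\delta(B(z)\psi)\,|\partial_z\det B(z)|$. Use the chart $\psi(y)=1$. The equations with index different from $y$ force $\psi=\varphi^y(z)$ and produce the factor $|\det B^{(y)}|^{-1}$. The remaining equation is $V_y=v_y(z)$. On its solution set,
\[
|\partial_z\det B|=|\det B^{(y)}|\,(\varphi^y)^*\Gamma\varphi^y .
\]
The determinants cancel, and averaging over $V_y$ gives \eqref{KR1}.

Formula \eqref{KR2} says that the roots have intensity of order $\Tr\Gamma$. Take $\eta_y$ to be the size of the links from $y$ to a given point. For $\alpha\le1$ the trace diverges with $N$. A root then lies very close to zero, and this resonance carries the eigenvector away from the point. For $\alpha>1$ the trace is bounded, so only boundedly many roots lie near zero. The infinitely many long links across a cut then act essentially on a space of bounded dimension, where they are a small perturbation.

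\subsection{Case 1 -- the localized phase $\alpha>1$}

\begin{theorem}\label{loc}
Let $\alpha>1$ and $\varepsilon>0$. There are $C,c>0$ such that, for all $H\in\cH$, $x\in\Lambda$ and $L\ge1$,
\begin{equation}\label{loceq}
Q_x\Big(\|\psi\|_{\{y:\,|y-x|\ge L\}}>L^{1-\alpha+\varepsilon}\,|\psi(x)|\Big)\le CL^{-c}.
\end{equation}
\end{theorem}

No smallness of the hopping is assumed, and there is no restriction on the energy.

\begin{corollary}\label{dyn}
Let $\alpha>1$. Then $\inf_NI_N>0$ for the PRBM. Uniformly over $H\in\cH$ and $x\in\Lambda$,
\begin{equation}\label{dyneq}
\E\sup_{t\in\R}\|e^{-itH}\delta_x\|^2_{\{y:\,|y-x|\ge L\}}\le CL^{-c}.
\end{equation}
The infinite matrix on $\ell^2(\Z)$ with variances satisfying \eqref{class} is almost surely essentially self-adjoint on the finitely supported vectors, and has pure point spectrum.
\end{corollary}

\begin{theorem}\label{poisson}
Consider the PRBM with $\alpha>1$. For every $E\in\R$ there is $\nu(E)\in(0,\infty)$ such that $\sum_j\delta_{N(\lambda_j-E)}$ converges in law to the Poisson process of intensity $\nu(E)$.
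\end{theorem}

The two theorems are proved in Section 4 and the corollary in Appendix B.

\begin{remark}
Theorem \ref{loc} also holds on a ring. List its sites as $x,x+1,x-1,x+2,x-2,\dots$. Distances in this list are at most twice the distances on the ring, so \eqref{class} holds with a larger $C_0$. The distance from $x$ does not decrease.
\end{remark}

\subsection{Case 2 -- resonant spreading and the phase $\alpha\le1$}

The next theorem is a rigorous form of the resonance count. It holds on both sides of the transition.

\begin{theorem}\label{spread}
Let $\alpha>1/2$ and $\varepsilon>0$. There is $\kappa>0$ with the following property. Let $H\in\cH$, $x\in\Lambda$ and $Y\subset\Lambda\setminus\{x\}$. Put $S=\sum_{y\in Y}\sigma_{xy}$, and suppose that $0<\max_{y\in Y}\sigma_{xy}\le\kappa S$. Then
\[
Q_x\big(\|\psi\|_Y\le\kappa^2S\,|\psi(x)|\big)\le\varepsilon .
\]
\end{theorem}

\begin{corollary}[The transition]\label{transition}
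Consider the PRBM and fix $\varepsilon>0$.
\begin{enumerate}
\item[(a)] Let $1/2<\alpha\le1$. Put $S_N=N^{1-\alpha}$ if $\alpha<1$ and $S_N=\log N$ if $\alpha=1$. For all large $N$ and all $x$,
\[
Q_x\big(|\psi(x)|^2>C_\varepsilon S_N^{-2}\big)\le\varepsilon .
\]
\item[(b)] Let $\alpha>1$. For $L_\varepsilon\le L\le N/5$ and all $x$, with $Q_x$-probability at least $1-\varepsilon$,
\[
c_\varepsilon L^{1-\alpha}\le\frac{\|\psi\|_{\{y:\,|y-x|\ge L\}}}{|\psi(x)|}\le L^{1-\alpha+\varepsilon}.
\]
\end{enumerate}
In particular, for $\alpha>1/2$ and every bandwidth, $I_N\to0$ if and only if $\alpha\le1$.
\end{corollary}

\subsection{Discussion of the method and open problems}

Once the eigenvector has been integrated out, Theorem \ref{KR} is a form of spectral averaging \cite{Weg,SW}, and we claim no novelty for the identity itself. The eigenpair Kac--Rice formula was used for Hermitian matrices in \cite{SI}. It has recently been applied to the Rosenzweig--Porter model \cite{FSS} and to non-Hermitian block band matrices \cite{Han}.

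Several other ingredients have predecessors. Decoupling a line at rare weak places goes back to Simon and Spencer \cite{SS}. Amplifying a small fractional moment at one scale is the principle of \cite{ASFH}. Stability of the resolvent under weak Gaussian perturbations is central to \cite{vSW1}, and a rigorous use of resonances to prove delocalization appears in \cite{AW}. Poisson statistics for the Anderson model are due to Minami \cite{Min}; our argument instead uses the Palm characterization behind the Chen--Stein method \cite{Chen}. The main new steps are the gap estimate of Lemma \ref{gap} and the cut estimate of Lemma \ref{cut}. The latter holds for all $\alpha>1$, whereas bounding the long links in operator norm would require $\alpha>3/2$.

We locate the transition, but some finer predictions of \cite{MFDQS,EM} are not proved here. These are the bound $I_N=O(1/N)$ and Wigner--Dyson statistics for $\alpha<1$, multifractality at $\alpha=1$, and the polynomial dependence of the localization length on $b$ for $\alpha>1$.

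\section{Proofs for the root count and for resonant spreading}

\subsection{The pencil has few roots near zero}

Put $M=\Gamma^{1/2}G\Gamma^{1/2}$. Since $\det B(z)=\det(H-E)\det(1-zM)$, the nonzero eigenvalues of $M$ are the numbers $1/z_j$.

\begin{lemma}\label{apriori}
In the setting of Theorem \ref{KR}, assume that $\rho_y\le C_0$ and $\Tr\Gamma\le C_1$. For $p>1$ and $\tau>0$ there is $C=C(C_0,C_1,p,\tau)$ such that, for all $t>0$ and $u_0\in\Z$,
\[
\Pp(\|M\|_p>t)\le\frac Ct,\qquad
\Pp\Big(\sum_u\jb{u-u_0}^{-\tau}|M|_{uu}>t\Big)\le\frac Ct .
\]
\end{lemma}

\begin{proof}
Let $m_j$ be the eigenvalues of $M$. By \eqref{KR2}, $\E\#\{j:|m_j|>r\}\le2C_0C_1/r$. Therefore $\Pp(\|M\|>t)\le C/t$, and
\[
\E\sum_j|m_j|^p\,\one\{|m_j|\le t\}\le\int_0^tpr^{p-1}\frac{2C_0C_1}{r}\,dr=Ct^{p-1}.
\]
Markov's inequality gives the first bound. For the second, take $p=1+\tau/2$. The sequence $\jb u^{-\tau}$ lies in $\ell^{p/(p-1)}$, and $\sum_u(|M|_{uu})^p\le\|M\|_p^p$. H\"older's inequality finishes the proof.
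\end{proof}

The lemma uses only the randomness of the diagonal. It therefore remains true conditionally on any collection of links, and after any deterministic shift of the diagonal.

\begin{lemma}\label{tight}
For $H\in\cH$, any $y,E,z,\Gamma$ and $K\ge1$,
\[
\Pp\big(|h_y^*B^{(y)}(z)^{-1}h_y|>K\big)\le CK^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\diag(\jb{u-y}^{-\alpha-1/2})$, whose trace is bounded. Put $M'=\Theta^{1/2}B^{(y)}(z)^{-1}\Theta^{1/2}$ and $g=\Theta^{-1/2}h_y$. The entries of $g$ are centred, independent of each other and of $M'$, and satisfy $\E|g_u|^2\le C\jb{u-y}^{-(\alpha-1/2)}$. Hence
\[
\E\big[\,|g^*M'g|\,\big|\,M'\big]\le\E\big[g^*|M'|g\,\big|\,M'\big]\le C\sum_u\jb{u-y}^{-(\alpha-1/2)}|M'|_{uu}.
\]
By Lemma \ref{apriori}, the last sum exceeds $K^{1/2}$ with probability at most $CK^{-1/2}$. On the complementary event, apply Markov's inequality.
\end{proof}

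\subsection{The pencil has no long gap}

\begin{lemma}\label{gap}
Let $H\in\cH$, $S=\Tr\Gamma>0$ and $0<\ell\le1/\max_y\eta_y$. For $K\ge|E|+1$,
\[
\Pp\big(\det B(z)\text{ has no root in }(-\ell,\ell)\big)\le CK^{-1/2}+\frac{Ce^{CK^2}}{\ell S}.
\]
\end{lemma}

\begin{proof}
Let $n(H)$ be the number of roots in $(-\ell,\ell)$. The roots are the eigenvalues of the Hermitian matrix \eqref{reduced} in Appendix A. If $\eta_y>0$, a change of $V_y$ perturbs that matrix by rank one, so it changes $n$ by at most one. Thus $n(H)=0$ implies $n(H^{y,z})\le1$.

Apply \eqref{KR2} with $F=\one\{|z|<\ell,\ n(H)\le1\}$. The sum on its left side is at most one, so
\[
1\ge\sum_y\eta_y\int_{-\ell}^{\ell}\E\big[\rho_y(v_y(z))\,\one\{n(H)=0\}\big]\,dz .
\]
For $|z|<\ell$ we have $|E+z\eta_y|\le K$. Lemma \ref{tight} then gives $\Pp(|v_y(z)|>2K)\le CK^{-1/2}$. Also $\rho_y\ge ce^{-CK^2}$ on $[-2K,2K]$. It follows that
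\[
1\ge2\ell S\,ce^{-CK^2}\big(\Pp(n(H)=0)-CK^{-1/2}\big).\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem \ref{spread} and Corollary \ref{transition}}

\begin{proof}[Proof of Theorem \ref{spread}]
Since $\int\lambda^2\,dQ_x=\sum_y\sigma_{xy}^2\le C$, we have
\begin{equation}\label{energy}
Q_x(|\lambda|>K_0)\le CK_0^{-2}.
\end{equation}
Fix $|E|\le K_0$. Let $G'$ be the resolvent at $E$ of $H$ with the site $x$ deleted, and let $P_Y$ be the coordinate projection onto $Y$. Put
\[
D=\diag(\sigma_{xy})_{y\ne x},\qquad \Gamma=P_YD,\qquad M=\Gamma^{1/2}G'\Gamma^{1/2}.
\]
Then $\|\varphi^x(E)\|_Y=\|P_YG'h_x\|$, where $h_x$ is Gaussian with covariance $D^2$ and is independent of $G'$.

Given $G'$, project $P_YG'h_x$ onto a top left singular vector of $P_YG'D$. The result is a centred Gaussian variable of variance $\|P_YG'D\|^2$. Hence
\[
\Pp\big(\|P_YG'h_x\|\le\kappa\|P_YG'D\|\big)\le\kappa\qquad(0<\kappa\le1).
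\]
Moreover $\|P_YG'D\|\ge\|P_YG'\Gamma\|\ge\|M\|$, because $P_YG'\Gamma$ has the same nonzero eigenvalues as the Hermitian matrix $M$.

The event $\|M\|\le\kappa S$ says that the pencil of the deleted matrix has no root in $(-\ell,\ell)$, where $\ell=1/(\kappa S)$. The hypothesis on $\max_Y\sigma_{xy}$ allows us to apply Lemma \ref{gap}. Together with \eqref{Qformula} and \eqref{energy}, this gives, for $K\ge K_0+1$,
\[
Q_x\big(\|\psi\|_Y\le\kappa^2S|\psi(x)|\big)\le CK_0^{-2}+CK_0\big(\kappa+K^{-1/2}+e^{CK^2}\kappa\big).
\]
Choose $K_0$ large, then $K$ large, and finally $\kappa$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{transition}]
For (a), take $Y=\Lambda\setminus\{x\}$. Then $S\ge cS_N\to\infty$, $\max_Y\sigma_{xy}\le C_0$ and $\|\psi\|_Y\le1$. Theorem \ref{spread} gives the stated bound, and \eqref{ipr} gives $I_N\le\varepsilon+C_\varepsilon S_N^{-2}$.

For (b), take $Y=\{y:|y-x|\ge L\}$. Then $S\ge cL^{1-\alpha}$ and $\max_Y\sigma_{xy}\le C_0L^{-\alpha}$, so Theorem \ref{spread} gives the lower bound for large $L$. The upper bound is Theorem \ref{loc}. The last assertion follows from (a) and Corollary \ref{dyn}.
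\end{proof}

\section{Proofs for the localized phase}

In this section $\alpha>1$. We fix $0<\delta<\alpha-1$ and put $\tau=\min\{1,(\alpha-1-\delta)/2\}$. Until Section 4.4, all estimates are uniform over $H\in\cH$ and $E\in\R$.

A \emph{weight} is a nonnegative function on $\Lambda$, identified with a diagonal matrix. Its \emph{mass} is its sum. For weights $\eta,\zeta$ define
\[
[A]_{\eta,\zeta}=\|\eta^{1/2}A\zeta^{1/2}\|_2=\Big(\sum_{u,v}\eta_u\zeta_v|A_{uv}|^2\Big)^{1/2}.
\]
If both masses are at most one, Lemma \ref{apriori} with $\Gamma=\eta+\zeta$ and $p=2$ gives
\begin{equation}\label{rms}
\Pp([G]_{\eta,\zeta}>t)\le C/t,\qquad \E[G]_{\eta,\zeta}^s\le C_s\quad(0<s<1).
\end{equation}
Other masses are handled by homogeneity.

\subsection{The effect of one cut}

A \emph{cut} at $k\in\Z$ separates the sites $u\le k$ from the sites $u>k$. Put $d_u=k+1-u$ on the left and $d_u=u-k$ on the right, and let
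\[
\gamma_u=d_u^{-1-\delta}.
\]
This weight has bounded mass. If $u,v$ are on opposite sides, then $|u-v|\ge\max(d_u,d_v)$. Since $\alpha\ge1+\delta+2\tau$, we get
\begin{equation}\label{links}
\frac{\sigma_{uv}^2}{\gamma_u\gamma_v}\le C\,|u-v|^{-2\tau}(d_ud_v)^{-\tau}.
\end{equation}
Let $H_0$ be $H$ with all links across the cut set to zero, and let $G_0=(H_0-E)^{-1}$. For nonzero weights $\eta,\zeta$ define $X\ge0$ by
\begin{equation}\label{defX}
[G-G_0]_{\eta,\zeta}=X\,[G_0]_{\eta,\gamma}\,[G_0]_{\gamma,\zeta}.
\end{equation}
Given an integer $R$, write $H-H_0=W_{\rm s}+W_{\rm l}$, where $W_{\rm s}$ contains the crossing links of length at most $R$. Use the notation $\widetilde W=\gamma^{-1/2}W\gamma^{-1/2}$, and put $\omega=\|\widetilde W_{\rm s}\|$.

\begin{lemma}\label{cut}
Let $R$ be sufficiently large, and condition on all links of $H$ of length at most $R$. With conditional probability at least $1-CR^{-\tau/4}$,
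\begin{equation}\label{Xbound}
X\le\omega\,(1+\omega R^{\tau/4})+2R^{-\tau/2}(1+\omega R^{\tau/4})^2 .
\end{equation}
Moreover $\E X^{s_0}\le C$ for $s_0=\tau/48$. The constants do not depend on $k,\eta,\zeta$.
\end{lemma}

\begin{proof}
\emph{Short links.} Let $H_1=H_0+W_{\rm s}$, $G_1=(H_1-E)^{-1}$, $M=\gamma^{1/2}G_1\gamma^{1/2}$ and $\mu=\|M\|$. Put
\[
A_i=\eta^{1/2}G_i\gamma^{1/2},\qquad B_i=\gamma^{1/2}G_i\zeta^{1/2}\qquad(i=0,1).
\]
The resolvent identity gives
\[
\eta^{1/2}(G_1-G_0)\zeta^{1/2}=-A_0(\widetilde W_{\rm s}-\widetilde W_{\rm s}M\widetilde W_{\rm s})B_0,
\]
\[
A_1=A_0(1-\widetilde W_{\rm s}M),\qquad B_1=(1-M\widetilde W_{\rm s})B_0 .
\]
Therefore
\begin{equation}\label{short}
[G_1-G_0]_{\eta,\zeta}\le\omega(1+\omega\mu)\|A_0\|_2\|B_0\|_2,\qquad
\|A_1\|_2\|B_1\|_2\le(1+\omega\mu)^2\|A_0\|_2\|B_0\|_2 .
\end{equation}

\emph{Long links.} The positive definite matrix
\[
\Pi=|M|+\frac{A_1^*A_1}{\|A_1\|_2^2}+\frac{B_1B_1^*}{\|B_1\|_2^2}
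\]
is independent of $W_{\rm l}$. The matrices
\[
J=\Pi^{-1/2}M\Pi^{-1/2},\qquad A'=A_1\Pi^{-1/2},\qquad B'=\Pi^{-1/2}B_1
\]
satisfy $\|J\|\le1$, $\|A'\|\le\|A_1\|_2$ and $\|B'\|\le\|B_1\|_2$. Put $\widehat W=\Pi^{1/2}\widetilde W_{\rm l}\Pi^{1/2}$ and $w=\|\widehat W\|_2$. The resolvent identity gives
\[
\eta^{1/2}(G-G_1)\zeta^{1/2}=-A_1\widetilde W_{\rm l}(1+M\widetilde W_{\rm l})^{-1}B_1=-A'\,\widehat W(1+J\widehat W)^{-1}B' .
\]
If $w\le1/2$, the Hilbert--Schmidt norm of this matrix is at most $2w\|A_1\|_2\|B_1\|_2$. With \eqref{short}, we obtain
\begin{equation}\label{Xdet}
X\le\omega(1+\omega\mu)+2w(1+\omega\mu)^2\qquad\text{on }\{w\le1/2\}.
\end{equation}

We now estimate $w^2=\Tr(\Pi\widetilde W_{\rm l}\Pi\widetilde W_{\rm l})$. The long links are centred and independent, and $|\Pi_{uv}|^2\le\Pi_{uu}\Pi_{vv}$. Summing over the ordered pairs $(u,v)$ that form long crossing links, and using \eqref{links}, we get
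\[
\E[w^2\mid H_1]\le2\sum_{u,v}\frac{\sigma_{uv}^2}{\gamma_u\gamma_v}\Pi_{uu}\Pi_{vv}\le CR^{-2\tau}(2+Z)^2,
\qquad Z=\sum_ud_u^{-\tau}|M|_{uu}.
\]
By Lemma \ref{apriori}, both $\mu$ and $Z$ are at most $R^{\tau/4}$ outside an event of conditional probability $CR^{-\tau/4}$. When $Z\le R^{\tau/4}$, Markov's inequality gives $\Pp(w>R^{-\tau/2}\mid H_1)\le CR^{-\tau/2}$. Now \eqref{Xbound} follows from \eqref{Xdet}.

\emph{The moment bound.} At most $R^2$ short links cross the cut, so \eqref{links} gives $\E\omega^2\le CR^2$. Hence $\Pp(\omega>R^2)\le CR^{-2}$, and \eqref{Xbound} yields
\[
\Pp(X>CR^6)\le CR^{-\tau/4}
\]
for all large $R$. The variable $X$ does not depend on $R$. Thus $\Pp(X>t)\le Ct^{-\tau/24}$, which implies $\E X^{s_0}\le C$.
\end{proof}

\subsection{Decay of the resolvent with some power}

Call two weights \emph{$L$-separated} if one support lies entirely to the left of the other, at distance at least $L$. Put $s=s_0/4$ and
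\[
m(L)=\sup\E[G]_{\eta,\zeta}^{s}.
\]
The supremum is over $H\in\cH$, $E\in\R$ and $L$-separated weights of mass at most one. The function $m$ is nonincreasing, and it is bounded by \eqref{rms}. By symmetry we may place $\eta$ on the left. Let $x$ be the rightmost point of its support. For a cut between the two supports we have $[G_0]_{\eta,\zeta}=0$, so \eqref{defX} becomes
\begin{equation}\label{factor}
[G]_{\eta,\zeta}=X\,Y_1Y_2,\qquad Y_1=[G_0]_{\eta,\gamma},\quad Y_2=[G_0]_{\gamma,\zeta}.
\end{equation}

\begin{lemma}\label{start}
We have $m(L)\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Fix a large $R$ and call a cut \emph{weak} if $\omega\le1/R$. This happens whenever at most $R^2$ specified Gaussian variables, each of variance at most $C_0^2$, are small enough in terms of $R$. Its probability is therefore at least some $p(R)>0$, uniformly over $\cH$.

The cuts at $x+R,x+2R,\dots$ have disjoint sets of short crossing links, so they are weak independently. At least $\lfloor(L-1)/R\rfloor$ of them lie between the supports. Hence one of these is weak with probability tending to one as $L\to\infty$.

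Condition on all links of length at most $R$, and choose the first weak cut. By Lemma \ref{cut} and the conditional form of \eqref{rms},
\[
X\le10R^{-\tau/2},\qquad Y_1\le R^{\tau/8},\qquad Y_2\le R^{\tau/8}
\]
outside an event of conditional probability $CR^{-\tau/8}$. On the good event, \eqref{factor} gives $[G]_{\eta,\zeta}\le10R^{-\tau/4}$. Letting $L\to\infty$ and then $R\to\infty$ shows that $[G]_{\eta,\zeta}\to0$ in probability, uniformly. The $s$-th powers are uniformly integrable by \eqref{rms}.
\end{proof}

\begin{lemma}\label{power}
We have $m(L)\le CL^{-c}$.
\end{lemma}

\begin{proof}
Use \eqref{factor} with the cut at $k=x+\lfloor L/2\rfloor$. Split $\gamma$ into the parts supported on $\{d_u\le L/4\}$ and on $\{d_u>L/4\}$. The first part is $L/4$-separated from both $\eta$ and $\zeta$. The second has mass at most $CL^{-\delta}$. Since $H_0\in\cH$, the definition of $m$ and \eqref{rms} give
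\begin{equation}\label{Ybound}
\E Y_i^s\le C\big(m(L/4)+L^{-\delta s/2}\big),\qquad \E Y_i^{4s}\le C .
\end{equation}
The variable $Y_1$ depends only on the block to the left of the cut, and $Y_2$ only on the block to the right. They are therefore independent. H\"older's inequality gives
\[
\E(XY_1Y_2)^s\le(\E X^{4s})^{1/4}\big(\E Y_1^{4s/3}\,\E Y_2^{4s/3}\big)^{3/4},
\qquad
\E Y_i^{4s/3}\le(\E Y_i^s)^{8/9}(\E Y_i^{4s})^{1/9}.
\]
Combining these bounds with Lemma \ref{cut}, we obtain
\[
m(L)\le C\big(m(L/4)+L^{-\delta s/2}\big)^{4/3}.
\]
By Lemma \ref{start}, the right side is at most $\frac12\big(m(L/4)+L^{-\delta s/2}\big)$ for all large $L$. Iterating this inequality proves the claim.
\end{proof}

\subsection{The sharp exponent and the proof of Theorem \ref{loc}}

\begin{proposition}\label{tail}
Let $T_L=\|G\delta_x\|_{\{y:\,|y-x|\ge L\}}$. For each $0<\delta<\alpha-1$ there are $r,C>0$ such that $\E T_L^r\le CL^{-\delta r}$ for all $L\ge1$.
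\end{proposition}

\begin{proof}
For a family of nonnegative variables, write $U\preceq L^{-\theta}$ if $\E U^r\le CL^{-\theta r}$ uniformly, for some $r\in(0,1)$. By Jensen's inequality, $r$ can always be decreased. Consequently a finite sum obeys the weakest of the bounds on its terms. By H\"older's inequality, exponents add under products. Lemma \ref{cut} says that $X\preceq1$. Below we use the cut from the proof of Lemma \ref{power}. Bounded values of $L$ are covered by \eqref{rms}.

\emph{Step 1: general weights.} Suppose that $[G]_{\eta,\zeta}\preceq L^{-\theta}$ for $L$-separated weights of mass at most one. Lemma \ref{power} provides such a $\theta>0$. The splitting of $\gamma$ used for \eqref{Ybound} gives $Y_i\preceq L^{-\min(\theta,\delta/2)}$. By \eqref{factor}, $\theta$ can be replaced by $\min(2\theta,\delta)$. After finitely many steps we reach $\theta=\delta$. From then on,
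\begin{equation}\label{Y2}
Y_2\preceq L^{-\delta/2}.
\end{equation}

\emph{Step 2: one weight is a point mass.} Suppose that, for some $\beta\ge0$,
\begin{equation}\label{beta}
[G]_{\delta_x,\zeta}\preceq L^{-\beta}
\end{equation}
whenever $\zeta$ has mass at most one and is $L$-separated from $\delta_x$. This holds for $\beta=0$ by \eqref{rms}. Take $\zeta$ uniform on each half of a dyadic shell around $x$. For some $r>0$ we obtain
\begin{equation}\label{shell}
\E\,\|G\delta_x\|^r_{\{y:\,\ell\le|y-x|<2\ell\}}\le C\ell^{(1/2-\beta)r}\qquad(\ell\ge1).
\end{equation}
Both \eqref{beta} and \eqref{shell} also hold for $G_0$.

Consider $Y_1^2=\sum_u\gamma_u|G_0(x,u)|^2$. Apply \eqref{beta} to the restrictions of $\gamma$ to $\{u\le x-L/4\}$ and to $\{u\ge x+L/4\}$. These sites contribute $\preceq L^{-\beta}$ to $Y_1$.

For $|u-x|<L/4$ we have $\gamma_u\le CL^{-1-\delta}$. Sum \eqref{shell} over dyadic shells, and use \eqref{rms} for $u=x$. The $r$-th moment of the contribution of these sites to $Y_1$ is then at most
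\[
CL^{-(1+\delta)r/2}\sum_{j\ge0:\,2^j\le L}2^{j(1/2-\beta)r}.
\]
This is at most $CL^{-\beta r}$ if $\beta\le1/2$, and at most $CL^{-(1+\delta)r/2}$ if $\beta>1/2$. Hence $Y_1\preceq L^{-\min(\beta,(1+\delta)/2)}$.

By \eqref{factor} and \eqref{Y2}, and by reflection when $\zeta$ lies to the left of $x$, the exponent $\beta$ in \eqref{beta} can be replaced by
\[
\min\Big(\beta,\frac{1+\delta}2\Big)+\frac\delta2 .
\]
After finitely many steps we reach $\beta=1/2+\delta$. Summing \eqref{shell} over $\ell=2^jL$, $j\ge0$, proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loc}]
We may assume that $\varepsilon<\alpha-1$. Take $\delta=\alpha-1-\varepsilon/2$ and $t=L^{1-\alpha+\varepsilon}$. Proposition \ref{tail} gives $\Pp(T_L>t)\le CL^{-\varepsilon r/2}$.

The Gaussian density $\rho_x$ satisfies
\[
\rho_x(v+u)+\rho_x(v-u)\ge2e^{-C_0^2/2}\rho_x(v)\qquad(|u|\le1).
\]
Thus, given all entries other than $V_x$, the event $|V_x-v_x(E)|\le1$ has probability at least $c\rho_x(v_x(E))$. On this event, \eqref{Gphi} gives $T_L\ge\|\varphi^x(E)\|_{\{|y-x|\ge L\}}$. Therefore
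\[
\E\big[\rho_x(v_x(E))\,\one\{\|\varphi^x(E)\|_{\{|y-x|\ge L\}}>t\}\big]\le C\,\Pp(T_L>t)\le CL^{-\varepsilon r/2}.
\]
By \eqref{Qformula} and \eqref{energy}, the left side of \eqref{loceq} is at most $CK_0L^{-\varepsilon r/2}+CK_0^{-2}$. Take $K_0=L^{\varepsilon r/6}$.
\end{proof}

\subsection{Poisson statistics}

Put $\Delta=\Lambda\cap[x-\ell,x+\ell]$. A subscript $\Delta$ refers to the restriction of $H$ to $\Delta$, with vectors extended by zero.

\begin{lemma}\label{local}
As $\ell\to\infty$, both $\|\varphi^x(E)-\varphi^x_\Delta(E)\|$ and $v_x(E)-v_{x,\Delta}(E)$ tend to zero in probability. The convergence is uniform over $H\in\cH$, $x\in\Lambda$ and bounded $E$. The variables $\|\varphi^x(E)\|$ and $v_x(E)$ are uniformly tight.
\end{lemma}

\begin{proof}
Fix $L$. Apply \eqref{defX} to the cut at $x+\ell$, with $\eta=\delta_x$ and $\zeta$ the indicator of $\{|y-x|<L\}$. By the argument for \eqref{Ybound} and Lemma \ref{start}, $[G_0]_{\delta_x,\gamma}\to0$ in probability as $\ell\to\infty$. The other two factors are tight. Apply the same argument to $H_0$ and the cut at $x-\ell-1$. It follows that
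\[
\|(G-G_\Delta)\delta_x\|_{\{|y-x|<L\}}\to0\quad\text{in probability}.
\]
Proposition \ref{tail} controls the sites with $|y-x|\ge L$ for both resolvents. Hence $\|(G-G_\Delta)\delta_x\|\to0$ in probability, and $\|G\delta_x\|$ is tight. By Lemma \ref{tight}, $v_x(E)$ and $1/G_{xx}=V_x-v_x(E)$ are tight, and the same holds in $\Delta$. The conclusions now follow from \eqref{Gphi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
All diagonal entries have the same density $\rho$, which is bounded and Lipschitz. By Lemma \ref{local}, the limit
\[
\nu(E)=\lim_{\ell\to\infty}\E\,\rho\big(v_{0,[-\ell,\ell]}(E)\big)
\]
exists. It is positive by tightness.

Put $E_u=E+u/N$. For fixed $\ell$, the functions $\varphi^x_\Delta$ and $v_{x,\Delta}$ are almost surely continuous at $E$. Let first $N\to\infty$ and then $\ell\to\infty$. For each fixed $u$, Lemma \ref{local} gives
\begin{equation}\label{approx}
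\|\varphi^x(E_u)-\varphi^x_\Delta(E)\|\to0,\qquad v_x(E_u)-v_{x,\Delta}(E)\to0
\end{equation}
in probability, uniformly over $\ell<x\le N-\ell$. The remaining sites form a vanishing fraction of $\Lambda$. The variables $\rho(v_{x,\Delta}(E))$ are identically distributed, and they are independent at distances greater than $2\ell$. Hence
\begin{equation}\label{lln}
\frac1N\sum_x\rho(v_x(E_u))\to\nu(E)\quad\text{in }L^1 .
\end{equation}

Let $g\ge0$ be a compactly supported step function, with jumps at finitely many points $u_i$. Put $\Xi=\sum_jg(N(\lambda_j-E))$ and $Z_N(t)=\E e^{-t\Xi}$. Let $\Xi^{x,u}$ be the value of $\Xi$ after $V_x$ is replaced by $v_x(E_u)$. Formula \eqref{KR2} with $\Gamma=1$ gives
\begin{equation}\label{Zprime}
Z_N'(t)=-\int g(u)\,\frac1N\sum_x\E\big[\rho(v_x(E_u))\,e^{-t\Xi^{x,u}}\big]\,du .
\end{equation}

Fix $u\notin\{u_i\}$. We claim that $\Xi^{x,u}=\Xi+g(u)$ with probability tending to one, on average over $x$. By additivity of inertia under Schur complements, the number of eigenvalues of $H$ below $E'$ is
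\[
n^{(x)}(E')+\one\{V_x<v_x(E')\},
\]
where $n^{(x)}$ is the corresponding count with the site $x$ deleted. We evaluate the indicator at the energies $E_{u_i}$.

For the original matrix, it has the same value for all $i$ with probability tending to one. Indeed, the numbers $v_x(E_{u_i})$ are close to each other by \eqref{approx}, while $V_x$ is independent of them and has a bounded density.

For the modified matrix, use the resolvent identity in the form
\[
v_x(E_{u_i})-v_x(E_u)=(E_{u_i}-E_u)\,\varphi^x(E_{u_i})^*\varphi^x(E_u).
\]
By \eqref{approx}, the inner product is close in probability to $\|\varphi_\Delta^x(E)\|^2\ge1$. So the indicator equals $\one\{u<u_i\}$ with probability tending to one. Taking differences between consecutive $u_i$ proves the claim.

Insert the claim and \eqref{lln} into \eqref{Zprime}. We get
\[
Z_N'(t)=-\nu(E)\,Z_N(t)\int g(u)e^{-tg(u)}\,du+o(1),
\]
with an error that is bounded and tends to zero for each $t\ge0$. Since $Z_N(0)=1$, integration gives
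\[
Z_N(1)\to\exp\Big(-\nu(E)\int(1-e^{-g(u)})\,du\Big).
\]
This is the Laplace functional of the Poisson process of intensity $\nu(E)$.
\end{proof}

\section{Appendices}

\subsection{Appendix A: Proof of Theorem \ref{KR}}

Every principal minor of $H-E$ is a nonzero polynomial in the diagonal entries, so it is almost surely nonzero. Let $Y=\{y:\eta_y>0\}$, and let $\Sigma$ be the Schur complement of $H-E$ onto $Y$. The roots $z_j$ are the eigenvalues of the Hermitian matrix
\begin{equation}\label{reduced}
\Gamma_Y^{-1/2}\,\Sigma\,\Gamma_Y^{-1/2}.
\end{equation}
This matrix is $\diag(V_y/\eta_y)_{y\in Y}$ plus a matrix that does not depend on $(V_y)_{y\in Y}$. Its discriminant is a polynomial in these variables, and it is nonzero when the values $V_y/\eta_y$ are far apart. The roots are therefore almost surely simple. A nonzero null vector cannot vanish on $Y$, so it can be normalized as stated.

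Fix $y\in Y$ and all entries except $V_y$. The matrix $B^{(y)}(z)$ is singular for only finitely many $z$. For each such $z$, at most one value of $V_y$ admits a null vector with $\psi(y)=1$. Indeed, if $V,V'$ admit such vectors $\psi,\psi'$, then $V-V'=\psi'^*(B-B')\psi=0$. These values of $z$ thus contribute nothing to the left side of \eqref{KR1}.

For every other $z$, the equation $B(z)\psi=0$ has a nonzero solution exactly when $V_y=v_y(z)$. That solution is proportional to $\varphi^y(z)$. Differentiating \eqref{phiv} gives
\[
v_y'(z)=\varphi^y(z)^*\Gamma\varphi^y(z)>0,
\]
so the normalized null vector satisfies $|\psi(y)|^2=1/v_y'(z)$. The Kac--Rice change of variables, applied on each interval where $v_y$ is smooth, gives
\[
\int\rho_y(V)\sum_{z:\,v_y(z)=V}\frac{F(z,H^{y,z})}{v_y'(z)}\,dV=\int\rho_y(v_y(z))\,F(z,H^{y,z})\,dz .
\]
Averaging over the other entries proves \eqref{KR1}. Multiplying by $\eta_y$ and summing over $y$ proves \eqref{KR2}. \qed

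\subsection{Appendix B: Proof of Corollary \ref{dyn}}

Take $\varepsilon=(\alpha-1)/2$ in Theorem \ref{loc}, and put $t_L=L^{(1-\alpha)/2}\le1$. Call an eigenvector \emph{good} if $\|\psi\|_{\{|y-x|\ge L\}}\le t_L|\psi(x)|$.

A good eigenvector has at least half of its mass on the at most $2L$ sites with $|y-x|<L$. Hence $\sum_y|\psi(y)|^4\ge1/(8L)$. Choose $L$ so that good eigenvectors have $Q_x$-probability at least $1/2$ for every $x$. Averaging over $x$ gives $I_N\ge1/(16L)$.

Next expand $e^{-itH}\delta_x=\sum_je^{-it\lambda_j}\overline{\psi_j(x)}\psi_j$. On $\{|y-x|\ge L\}$, the good terms have total norm at most $t_L\sum_j|\psi_j(x)|^2=t_L$. The sum of the other terms has squared norm $\sum_{j\text{ not good}}|\psi_j(x)|^2$, whose expectation is at most $CL^{-c}$. Both bounds are independent of $t$, which proves \eqref{dyneq}.

Finally consider the infinite matrix, whose rows are almost surely square summable. Let $W_n$ be the block of links between $I=[-n,n]$ and its complement. Since $\alpha>1$, we have $\sup_n\E\|W_n\|_2^2<\infty$. By Fatou's lemma, $\liminf_n\|W_n\|<\infty$ almost surely. Suppose that $f\in\ell^2(\Z)$ solves $Hf=\pm if$. Pairing with $f\one_I$ and taking imaginary parts gives
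\[
\|f\|_I^2\le\|W_n\|\,\|f\|\,\|f\|_{\Z\setminus I}.
\]
Thus $f=0$, and $H$ is essentially self-adjoint. Its finite restrictions therefore converge to it in the strong resolvent sense, and \eqref{dyneq} passes to the limit by Fatou's lemma. Almost surely, the orbit of each $\delta_x$ is then tight in space uniformly in time. By the RAGE theorem, every $\delta_x$ lies in the pure point subspace. \qed

\end{document}
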